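# Adaptivity Makes Monotonicity Testing Subpolynomial on Every DAG

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fischer et al. (2002) showed that monotonicity of a real-valued function on an $n$-vertex DAG can be tested with $O(\sqrt{n/\varepsilon})$ queries. Yoshida (2026) showed that the exponent $1/2$ is optimal for non-adaptive testers. We show that the optimal exponent for adaptive testers is $0$: for fixed $\varepsilon$, every DAG has a one-sided tester with $n^{O(1/\log\log n)}$ queries. With $r$ rounds of queries, the optimal exponent lies between $1/(2r)$ and $1/(r+1)$. We also raise the lower bound for unrestricted testers from $\Omega(\log n)$ to $2^{\Omega((\log n)^{1/3})}$.

## 1. Introduction

Let $G$ be a known DAG on $n$ vertices. A real-valued function $f$ on its vertices is *monotone* if $f(x)\le f(y)$ whenever $x$ reaches $y$. It is *$\varepsilon$-far* if more than $\varepsilon n$ values must be changed to make it monotone.

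An *$\varepsilon$-tester* queries values of $f$. It accepts monotone functions and rejects $\varepsilon$-far functions, each with probability at least $2/3$. It is *one-sided* if it always accepts monotone functions. As in [Y], only queries are counted. An *$r$-round* tester makes its queries in $r$ batches, each chosen after seeing the earlier answers. One round means non-adaptive.

### Previous results

Fischer, Lehman, Newman, Raskhodnikova, Rubinfeld and Samorodnitsky [FLNRRS] gave a non-adaptive tester with $O(\sqrt{n/\varepsilon})$ queries. They also proved a non-adaptive lower bound of $n^{\Omega(1/\log\log n)}$, valid for Boolean functions.

Yoshida [Y] determined the non-adaptive complexity for real-valued functions. Suppose the transitive reduction has $n^{c+o(1)}$ edges and the transitive closure has $n^{d+o(1)}$ edges, where $1\le c\le d\le2$. For small fixed $\varepsilon$, the worst-case non-adaptive complexity is $n^{u(c,d)\pm o(1)}$, where
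$$u(c,d)=\min\Big\{\frac12,\ \frac c3,\ \frac{c+d}2-1\Big\}.$$

To our knowledge, no better upper bound for general DAGs was known with adaptivity. The best adaptive lower bound for fixed $\varepsilon$ was $\Omega(\log n)$, on the line [EKKRV, F] and on hypergrids [CS]. The recent hypercube lower bound [CCCPS] is $(\log n)^{1/2-o(1)}$ in terms of the domain size $n$. Chakrabarty and Seshadhri [CS] asked for comparison-based lower bounds on general posets.

### New results

**Theorem 1.** There is an absolute constant $C>1$ such that the following holds. For every $n$-vertex DAG, every integer $r\ge1$ and all $\varepsilon,\delta\in(0,1]$, there is a one-sided $r$-round $\varepsilon$-tester that makes at most
$$n^{(1+\delta)/(r+1)}\,(2/\varepsilon)^{(C/\delta)^{r+2}}$$
queries. It uses only comparisons between queried values. In particular, $n^{O(1/\log\log n)}$ adaptive queries suffice for every fixed $\varepsilon$.

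For the last assertion, take $\delta=1$ and $r+2=\lfloor \ln\ln n/(2\ln C)\rfloor$. The second factor is then at most $(2/\varepsilon)^{\sqrt{\ln n}}$. Letting $r$ grow slowly also gives $n^{o(1)}$ queries whenever $\varepsilon=n^{-o(1)}$.

Thus adaptivity replaces the exponent $u(c,d)$ by $0$ for every $(c,d)$. Two rounds already reduce the worst case from $n^{1/2-o(1)}$ to $n^{1/3+o(1)}$.

**Theorem 2.** For every fixed $r\ge1$ and $\delta>0$, there are infinitely many $n$ and $n$-vertex DAGs on which every $r$-round $\frac1{10}$-tester, even with two-sided error, makes at least $n^{1/(2r)-\delta}$ queries.

The case $r=1$ is Yoshida's bound. By Theorems 1 and 2, the optimal exponent for $r$ rounds is $\Theta(1/r)$.

**Theorem 3.** There is an absolute constant $\varepsilon_0>0$ such that, for infinitely many $n$, some $n$-vertex DAG requires $2^{\Omega((\log n)^{1/3})}$ queries for every adaptive $\varepsilon_0$-tester, even with two-sided error.

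So Theorem 1 cannot be improved to a polylogarithmic bound. We do not close the gap between Theorems 1 and 3, or the gap between $1/(2r)$ and $1/(r+1)$. Our tester is computable by a finite linear program, but we do not claim that it is time-efficient.

Notation is local to each of the following sections.

## 2. The tester

By the minimax theorem, we may assume that the input comes from a known distribution. Conditioning on a few random queries makes typical pairs of vertices nearly independent. If no edge is now likely to be violated, then the endpoints of potentially violated edges must be negatively correlated. Correlation along edges without global correlation forces many large eigenvalues. These yield a much smaller vertex set in which violations are still dense, and we recurse on that set.

The conditioning step is the pinning, or correlation rounding, argument of [M, BRS, RT]. The spectral step adapts ideas of Arora, Barak and Steurer [ABS] and of [BRS].

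### 2.1 A search problem

Fix a bipartite graph on $V=L\sqcup R$. An *input* is a linear order on $V$, written as an injective function $f$. An algorithm learns only the relative order of the vertices it queries. An edge $xy$ with $x\in L$ and $y\in R$ is *violated* if $f(x)>f(y)$.

For each input, fix a maximum matching $M_f$ of violated edges. Write $M_f[S]$ for the set of its edges with both ends in $S$.

**Proposition 4.** Let $0<\alpha_0\le1/2$, $0<\delta\le1$ and $r\ge1$. There is a randomized $r$-round algorithm that finds a violated edge with probability at least $2/3$ whenever $2|M_f|\ge\alpha_0|V|$. It makes at most $|V|^{(1+\delta)/(r+1)}\alpha_0^{-(C'/\delta)^{r+2}}$ queries, for an absolute constant $C'$.

*Proof of Theorem 1 from Proposition 4.* Let $L$ and $R$ be copies of the vertex set of the DAG. Join $x_L$ to $y_R$ when $x$ reaches $y$. Order the copies by function value, breaking ties first in favor of placing left copies lower and then by a fixed rule. The violated edges are exactly the pairs that violate monotonicity.

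Take a maximal family of disjoint violating pairs. The function is monotone on the remaining vertices, and a monotone partial function extends to a monotone total function. So for an $\varepsilon$-far function the family has more than $\varepsilon n/2$ pairs. Apply Proposition 4 with $|V|=2n$ and $\alpha_0=\varepsilon/2$, and reject exactly when a violation is found. ∎

### 2.2 A spectral lemma

Unmarked vector norms are Euclidean, and $\|\cdot\|_F$ is the Frobenius norm.

**Lemma 5.** Let $H$ be a symmetric nonnegative $N\times N$ matrix with row sums at most $1$, supported on the edges of a bipartite graph. Let $\Sigma$ be positive semidefinite. Suppose $\theta,D,\rho>0$ and an integer $T\ge1$ satisfy
$$\operatorname{tr}\Sigma\le N,\qquad \|\Sigma\|_F^2\le N^2/D,\qquad |\operatorname{tr}(H\Sigma)|\ge\theta N,\qquad \theta^{2T}D\ge e^\rho .$$
Then there are an integer $j$ with $1\le j\le(\ln N)/\rho$ and a nonempty index set $S'$ such that, with $\lambda=\exp(-2j^2\rho/T)$,
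$$|S'|\le 8\lambda^{-3}e^{-j\rho}N,\qquad \sum_{u,v\in S'}H_{uv}\ge\frac{\lambda^2}{8}|S'|.$$

*Proof.* **A walk that spreads slowly.** Let $\xi_i$ be an orthonormal eigenbasis of $H$, with eigenvalues $\sigma_i\in[-1,1]$. Put $c_i=\xi_i^{\top}\Sigma\xi_i/N\ge0$. Then
$$\sum_i c_i\le1,\qquad \sum_i c_i^2\le 1/D,\qquad \sum_i c_i|\sigma_i|\ge\theta.$$
Jensen's inequality gives $\sum_i c_i|\sigma_i|^T\ge\theta^T$. By Cauchy–Schwarz,
$$\|H^T\|_F^2=\sum_i\sigma_i^{2T}\ge\theta^{2T}D\ge e^\rho ,$$
where $H^T$ is the $T$-th power of $H$. Hence some standard basis vector $p_0$ satisfies $N\|H^Tp_0\|^2\ge e^\rho$.

Put $p_t=H^tp_0$ and $g_t=\ln(N\|p_t\|^2)$. Then $p_t\ge0$, $\|p_t\|_1\le1$, and
$$\ln N=g_0\ge g_1\ge\dots\ge g_T\ge\rho.$$
The sum $\sum_{t<T}(1/g_{t+1}-1/g_t)$ is at most $1/\rho$. So some $t<T$ satisfies $g_t-g_{t+1}\le g_t^2/(T\rho)$.

Let $j=\lfloor g_t/\rho\rfloor$. Then $1\le j\le(\ln N)/\rho$ and $j\rho\le g_t\le2j\rho$. Therefore
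$$\|p_{t+1}\|\ge\lambda\|p_t\|,\qquad \|p_t\|^{-2}\le e^{-j\rho}N.$$

**Truncation.** Let $z=p_t/\|p_t\|+p_{t+1}/\|p_{t+1}\|$. The two summands are supported on opposite sides of the bipartition. Thus
$$\|z\|^2=2,\qquad z^\top Hz\ge2\lambda,\qquad \|z\|_1\le \frac{2}{\lambda\|p_t\|}.$$
Put $\tau=\lambda/(2\|z\|_1)$ and $w_u=\max(z_u-\tau,0)$. Since $w_uw_v\ge z_uz_v-\tau(z_u+z_v)$, we get
$$w^\top Hw\ge2\lambda-2\tau\|z\|_1=\lambda.$$
The support of $w$ has size at most $\|z\|_1/\tau\le8\lambda^{-3}e^{-j\rho}N$.

**Rounding.** We have $\sum_{u,v}H_{uv}\max(w_u,w_v)^2\le2\|w\|^2\le4$. Cauchy–Schwarz now gives
$$\sum_{u,v}H_{uv}\min(w_u,w_v)^2\ge\frac{\lambda^2}4\ge\frac{\lambda^2}8\|w\|^2.$$
For $s>0$, let $S_s=\{u:w_u^2>s\}$. The left side equals $\int_0^\infty\sum_{u,v\in S_s}H_{uv}\,ds$, and $\|w\|^2=\int_0^\infty|S_s|\,ds$. So some nonempty $S_s$ has both required properties. ∎

### 2.3 One round of queries

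Fix $\delta\in(0,1]$ and a real number $B>1$. Put
$$\Lambda=2200/\delta,\qquad K=\lceil B^{1+\delta}\rceil .$$
A *state* $(\mu,S,k,\alpha)$ consists of a distribution $\mu$ on inputs, a nonempty set $S\subseteq V$, an integer $k\ge0$ and a number $\alpha\in(0,1/2]$, such that
$$|S|\le B^k,\qquad \mathbb E_{f\sim\mu}\,2|M_f[S]|\ge\alpha|S|,\qquad B\ge\alpha^{-\Lambda^{k+1}}.\tag{1}$$

**Lemma 6.** Let $(\mu,S,k,\alpha)$ be a state with $k\ge1$, and let $f\sim\mu$. One batch of at most $2K$ queries yields an observation $Z$ with the following property. With probability at least $\alpha/8$, the conditional law $\mu'$ of $f$ given $Z$ satisfies one of:

- **(a)** Some edge is violated with $\mu'$-probability at least $\alpha^{11}$.
- **(b)** $(\mu',S',k-j,\alpha^{\Lambda^j})$ is a state for some $S'\subseteq S$ and some integer $1\le j\le k$.

*Proof.* Let $N=|S|$. If $N\le K$, query all of $S$. With probability at least $\alpha$ this reveals a violated edge, and (a) holds. So assume $N>K$. The third condition in (1) holds automatically for the tuple in (b), so only the first two need checking.

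**Step 1: buckets.** Draw $K$ independent uniform pivots $p_1,\dots,p_K\in S$. For $v\in S$, let
$$\beta(v)=|\{i:f(p_i)<f(v)\}|\in\{0,\dots,K\}.$$
Call the level sets of $\beta$ *buckets*. Two vertices whose ranks in $S$ differ by $d$ share a bucket with probability $(1-d/N)^K$. So, for fixed $f$, the bucket of any given vertex has expected size at most $1+2N/K\le3N/K$.

Let $M^*$ consist of the edges of $M_f[S]$ whose left end lies in a bucket of size at most $12N/K$. By Markov's inequality, each edge is kept with probability at least $3/4$. Hence $\mathbb E[2|M^*|/N]\ge3\alpha/4$.

**Step 2: conditioning.** Draw further independent uniform vertices $v_1,\dots,v_K\in S$, and query them together with the pivots. Let $Z_i$ record the names of the pivots and the pairs $(v_1,\beta(v_1)),\dots,(v_i,\beta(v_i))$. Set $Z=Z_i$ for a uniformly random $i\in\{0,\dots,K-1\}$, and discard all other information. Given $Z$, both $\beta$ and $M^*$ are functions of $f$.

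Let $\eta_i$ be the average over $u\in S$ of the conditional entropy of $\beta(u)$ given $Z_i$. Then $0\le\eta_i\le\ln(K+1)$, and
$$\eta_i-\eta_{i+1}=\frac1{N^2}\sum_{u,v\in S}I(\beta(u);\beta(v)\mid Z_i),$$
where $I$ denotes mutual information. By telescoping, the average of this quantity over $i$ is at most $\ln(K+1)/K$.

It follows that, with probability at least $\alpha/8$ over $Z$,
$$\mathbb E_{\mu'}|M^*|\ge\frac{\alpha N}4
\qquad\text{and}\qquad
\frac1{N^2}\sum_{u,v\in S}I_{\mu'}(\beta(u);\beta(v))\le\frac{8\ln(K+1)}{\alpha K}.\tag{2}$$
Indeed, the first inequality holds with probability at least $\alpha/4$, because $2|M^*|/N\le1$. The second fails with probability at most $\alpha/8$, by Markov's inequality. Fix a $Z$ satisfying (2). From now on, all probabilities refer to $\mu'$.

**Step 3: thresholds.** Put $\gamma=\alpha/16\ge\alpha^5$.

- For $x\in S\cap L$, let $h(x)$ be the largest $i$ with $\Pr[\beta(x)\ge i]\ge\gamma$. Let $E_x$ be the event $\beta(x)\ge h(x)$.
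- For $y\in S\cap R$, let $h(y)$ be the smallest $i$ with $\Pr[\beta(y)\le i]\ge\gamma$. Let $E_y$ be the event $\beta(y)\le h(y)$.

Each $E_v$ has probability at least $\gamma$. Each of the events $\beta(x)>h(x)$ and $\beta(y)<h(y)$ has probability less than $\gamma$.

Delete from $M^*$ every edge $xy$ with $\beta(x)>h(x)$ or $\beta(y)<h(y)$. In expectation at most $\gamma N$ edges are deleted, so at least $3\gamma N$ remain. Every remaining edge satisfies
$$h(x)\ge\beta(x)\ge\beta(y)\ge h(y).$$
Call a remaining edge *flat* if $h(x)=h(y)$, and *steep* otherwise.

**Step 4: many flat edges.** Suppose the expected number of flat edges is at least $\gamma N$. Let $S_i=\{v\in S:h(v)=i\}$, and let $m_i$ be the expected number of flat edges inside $S_i$. The sets $S_i$ partition $S$, so some nonempty $S_i$ has $m_i\ge\gamma|S_i|$.

All flat edges inside $S_i$ lie in bucket $i$. If there is such an edge, that bucket has size at most $12N/K$. Hence $m_i\le12N/K$, and
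$$|S_i|\le\frac{192N}{\alpha K}\le\frac NB,$$
using $B^\delta\ge\alpha^{-2200}$. Since $2\gamma\ge\alpha^\Lambda$, conclusion (b) holds with $S'=S_i$ and $j=1$.

**Step 5: many steep edges.** Otherwise the expected number of steep edges is at least $2\gamma N$. Let $H_{uv}$ be the probability that $\{u,v\}$ is a steep edge. The steep edges always form a matching, so $H$ is a matrix of the kind in Lemma 5. Its entries sum to at least $4\gamma N$. Let $\Sigma$ be the covariance matrix of the indicators of the events $E_v$.

If $x\in L$ and $H_{xy}>0$, then $h(x)>h(y)$. In that case $E_x\cap E_y$ implies that $xy$ is violated. Assume that (a) fails. Then $\Pr[E_x\cap E_y]<\alpha^{11}\le\gamma^2/2$, so $\Sigma_{xy}\le-\gamma^2/2$. Consequently
$$|\operatorname{tr}(H\Sigma)|\ge2\gamma^3N\ge\theta N,\qquad\text{where }\theta=\alpha^{15}.$$
Clearly $\operatorname{tr}\Sigma\le N$. Pinsker's inequality gives $\Sigma_{uv}^2\le\frac12I_{\mu'}(\beta(u);\beta(v))$. By (2),
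$$\|\Sigma\|_F^2\le N^2/D,\qquad\text{where }D=\frac{\alpha K}{4\ln(K+1)}.$$

It remains to choose the parameters. Write $a=\ln(1/\alpha)\ge\ln2$ and $b=\ln B$. By (1),
$$\delta b\ge2200\,\Lambda^ka.\tag{3}$$
Take $\rho=(1+\delta/2)b$ and $T=\lfloor\delta b/(120a)\rfloor\ge\delta b/(240a)$. Then $\theta^{2T}\ge e^{-\delta b/4}$.

By (3), $1/\alpha\le e^{\delta b/8}$ and $\delta^2b\ge1536$. The latter gives
$$4\ln(K+1)\le12b\le(\delta b)^2/128\le e^{\delta b/8}.$$
Thus $D\ge e^{(1+3\delta/4)b}$, and so $\theta^{2T}D\ge e^\rho$.

Lemma 5 now supplies $S'$ and $j\le(\ln N)/\rho\le k$, with $\ln(1/\lambda)\le720j^2a/\delta$. Using $j^2\le\Lambda^{j-1}$ and (3), we obtain
$$8\lambda^{-3}\le e^{\Lambda j^2a}\le e^{\Lambda^ja}\le e^{\delta b/2}.$$
Therefore $|S'|\le e^{\delta b/2-j\rho}N\le N/B^j$. Also,
$$\mathbb E_{\mu'}\,2|M_f[S']|\ge\sum_{u,v\in S'}H_{uv}\ge\frac{\lambda^3}8|S'|\ge\alpha^{\Lambda^j}|S'|.$$
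This is (b). ∎

### 2.4 Proof of Proposition 4

Let $\mu$ be any distribution on inputs with $2|M_f|\ge\alpha_0|V|$. Put
$$B=\max\big\{|V|^{1/(r+1)},\ \alpha_0^{-\Lambda^{r+2}}\big\},\qquad \omega=\alpha_0^{\Lambda^{r+1}}.$$
Then $(\mu,V,r+1,\alpha_0)$ is a state.

While the current state has $k\ge3$, apply Lemma 6. In case (a), query that edge in one final round. In case (b), move to the new state. If neither holds, give up. The lemma is applied at most $r-1$ times. The quantity $\alpha^{\Lambda^k}$ always equals $\omega$, so $\alpha\ge\omega$ throughout.

If we reach $k\le2$, then $N=|S|\le K^2$, and we use one final round. If $N\le2K$, query all of $S$. This succeeds with probability at least $\alpha$.

Otherwise, query a uniform subset of $S$ of size $2K$. For fixed $f$, let $X$ count the edges of $M_f[S]$ inside this subset. Each edge is included with probability at least $2K^2/N^2\ge2/N$, and these events are pairwise negatively correlated. The second moment method gives
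$$\Pr[X>0]\ge\frac{\mathbb EX}{1+\mathbb EX}\ge\frac{|M_f[S]|}N.$$
Averaging over $f$, this round succeeds with probability at least $\alpha/2$.

Thus, for every $\mu$, some $r$-round algorithm with at most $2Kr$ queries succeeds with probability at least $\omega^{11r}$. There are finitely many inputs and finitely many deterministic algorithms of this kind. By the minimax theorem, one randomized algorithm has this success probability on every admissible input.

Run $\lceil2\omega^{-11r}\rceil$ independent copies of it in parallel. The success probability becomes at least $2/3$. Since
$$K\le2|V|^{(1+\delta)/(r+1)}\alpha_0^{-2\Lambda^{r+2}},$$
the query bound follows for a suitable $C'$. ∎

## 3. The lower bound for $r$ rounds

We compose many copies of Yoshida's positive-matching construction [Y], in the style of pointer chasing. The hidden index at each level determines which coordinate the next level reads. Both here and in Section 4, the YES and NO inputs differ only in correlated noise, as in [FLNRRS, Y].

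Fix integers $k,h\ge2$, and let $J=rh$. Fix a power of two $\kappa\ge4kJ$. Let $P$ be a power of two tending to infinity.

**Yoshida's gadget.** Let $X=[\kappa P]^k\times[\kappa P^2]$ and $A=[P]^k$. Take a left and a right copy of $X$. For $a\in A$, let $M_a$ match $(x,z)_L$ to $(x+a,z+\|a\|^2)_R$ whenever the latter exists. These matchings are edge-disjoint. Each has at least $(1-2k/\kappa)|X|\ge(1-\frac1{2J})|X|$ edges. Define
$$g_a((x,z)_L)=z-2a\cdot x,\qquad g_a((x,z)_R)=z-2a\cdot x+\|a\|^2.$$
For every edge $(u,v)\in M_b$,
$$g_a(v)-g_a(u)=\|a-b\|^2.\tag{4}$$

**The DAG.** Since $|X|$ is a power of two, we may identify $X$ with a finite field. Choose distinct field elements $\xi(i,a)$ for $i\in[J]$ and $a\in A$. Fix any $a_0\in A$.

The vertices are a left and a right copy of the polynomials of degree less than $J$ over this field. Thus
$$n=2|X|^J=\Theta(P^{(k+2)rh}).$$
Given $\mathbf a=(a_1,\dots,a_J)\in A^J$ and a vertex $v$, let $v[i]$ be the evaluation $v(\xi(i,a_{i-1}))$. We view it as a gadget vertex on the same side as $v$. By interpolation, $v\mapsto(v[1],\dots,v[J])$ is a bijection from each side onto $X^J$. Hence
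$$\mathcal M_{\mathbf a}=\{(u,v):(u[i],v[i])\in M_{a_i}\text{ for all }i\}$$
is a matching with at least $(1-\frac1{2J})^Jn/2\ge n/4$ edges. The DAG is the union of all the $\mathcal M_{\mathbf a}$, directed from left to right.

**The distributions.** Choose $\mathbf a$ uniformly. Write $u\sim_iv$ if, for every $j\le i$, the gadget vertices $u[j]$ and $v[j]$ are identical or are matched by $M_{a_j}$.

The relation $\sim_i$ is an equivalence relation. It depends only on $a_1,\dots,a_i$, and it refines $\sim_{i-1}$. The relation $\sim_0$ has a single class. The classes of $\sim_J$ are singletons and the edges of $\mathcal M_{\mathbf a}$.

Let $T$ be a large integer. For each $i\in[J]$, give every $\sim_{i-1}$-class an independent uniform offset in $\{0,\dots,T-1\}$. Let $\theta_i(v)$ be the offset of the class of $v$, and put
$$F_i(v)=\big(g_{a_i}(v[i])+\theta_i(v)\big)\bmod T.$$
Choose $T$ so large that, with probability $1-o(1)$, all these sums already lie in $[0,T)$.

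Also give every $\sim_J$-class an independent uniform bit. In the YES distribution, $F_{J+1}(v)$ is the bit of the class of $v$. In the NO distribution, this bit is complemented at right vertices. Let $f(v)$ be the integer with base-$T$ digits $F_1(v),\dots,F_{J+1}(v)$, most significant first.

*A YES function is monotone with probability $1-o(1)$.* Assume no reduction modulo $T$ occurs, and consider an edge $(u,v)\in\mathcal M_{\mathbf b}$. If $\mathbf b=\mathbf a$, all digits agree. Otherwise, let $i$ be the first index with $b_i\ne a_i$. The first $i$ evaluation points are the same for $\mathbf a$ and $\mathbf b$. So $u\sim_{i-1}v$ and $(u[i],v[i])\in M_{b_i}$. By (4), the first $i-1$ digits agree and $F_i(u)<F_i(v)$.

*A NO function is $\frac1{10}$-far with probability $1-o(1)$.* The matching $\mathcal M_{\mathbf a}$ has at least $n/4$ edges, and each is violated independently with probability $1/2$.

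**Indistinguishability.** Fix distinct vertices $u,v$, an integer $0\le j<r$, and the indices $a_1,\dots,a_{jh}$. We claim that, over uniform remaining indices,
$$\Pr[u\sim_{(j+1)h}v]\le(J/|A|)^{h-1}.\tag{5}$$
If $u$ and $v$ are on the same side, equivalence requires $\xi(i,a_{i-1})$ to be a root of the nonzero polynomial $u-v$ for each $jh+2\le i\le(j+1)h$. These are $h-1$ independent events, each of probability at most $J/|A|$. If $u$ and $v$ are on opposite sides, then given $a_{i-1}$, at most one value of $a_i$ matches $u[i]$ with $v[i]$. This proves (5).

Now fix a deterministic $r$-round algorithm with at most $q$ queries. Let $\tau_j$ be the transcript of its first $j$ rounds, and let $Q_j$ be the set of vertices queried in them. Call $(\tau_j,\mathbf a)$ *good* if, for every $i\le j$, no two vertices of $Q_i$ are $\sim_{ih}$-equivalent. Goodness depends only on $\tau_j$ and $a_1,\dots,a_{jh}$.

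Fix a good pair. The probability $\Pr[\tau_j\mid\mathbf a]$ is the probability that $f$ takes prescribed values on the fixed set $Q_j$. The law of the first $jh$ digits depends only on $a_1,\dots,a_{jh}$. All later digits on $Q_j$ are uniform and independent of everything else, because they use distinct offsets and bits. Hence $\Pr[\tau_j\mid\mathbf a]$ is the same under YES and NO, and it does not depend on the later indices.

So, conditioned on good values of $\tau_j,a_1,\dots,a_{jh}$, the later indices are uniform. The set $Q_{j+1}$ is determined by $\tau_j$. By (5), goodness is lost in round $j+1$ with probability at most $q^2(J/|A|)^{h-1}$.

Good pairs have equal probability under YES and NO. So the two transcript distributions are within total variation distance $rq^2(J/|A|)^{h-1}$. Averaging extends this bound to randomized algorithms. A tester needs distance at least $1/3-o(1)$, so
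$$q=\Omega\big(P^{k(h-1)/2}\big)=\Omega\Big(n^{\frac1{2r}\cdot\frac k{k+2}\cdot\frac{h-1}h}\Big).$$
Taking $k$ and $h$ large proves Theorem 2. ∎

## 4. The lower bound for unrestricted testers

Here the vertices are tagged subsets of a large universe, and the function counts elements of a hidden random set. An edge replaces $s$ elements according to a sparse list of rules. It can be violated only if all removed elements, and none of the inserted elements, belong to the hidden set.

Let $s$ be a large even integer, and put
$$t=s^2,\qquad N=2^s,\qquad q=\lfloor2^{s/20}\rfloor,\qquad m=qt\le N^{1/12},$$
$$\Delta_0=\frac{N(tN/4)^s}{(s!)^2},\qquad \Delta=e^5\Delta_0,\qquad p=\frac1{4\Delta},\qquad \varepsilon_0=\frac{e^{-10}}{300}.$$
All asymptotics are as $s\to\infty$.

### 4.1 The construction

The vertices are a left and a right copy of the pairs $(\sigma,x)$, where $\sigma\in[N]$ is a *tag* and $x$ is a $t$-subset of $[N]$. Thus $n=2N\binom Nt\le2^{2s^3}$.

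A *rule* is a tuple $(\sigma,I,\sigma',O)$, where $\sigma,\sigma'$ are tags and $I,O$ are disjoint $s$-subsets of $[N]$. It generates all edges $(\sigma,x)_L\to(\sigma',y)_R$ with $x\setminus y=I$ and $y\setminus x=O$. The edges of one rule form a matching, and an edge determines its rule. Our DAG consists of the edges generated by a set $\mathcal R$ of rules, chosen below.

For $W\subseteq[N]$, we use the following terms.

- $W$ is *typical* if $\big||W|-N/2\big|\le N/s^2$.
- A vertex $(\sigma,x)$ is *balanced* if $\big||x\cap W|-t/2\big|\le2s$.
- A rule is *live* if $I\subseteq W$ and $O\cap W=\emptyset$.

Let $\Gamma_W$ be the undirected graph on the balanced vertices whose edges come from all live rules. Let $\Gamma_W(\mathcal R)$ be its spanning subgraph that uses only rules in $\mathcal R$.

To sample a function, choose $W$ uniformly. Give each component of $\Gamma_W(\mathcal R)$ an independent uniform bit. In the YES distribution, a balanced vertex whose component has bit $c$ receives the value
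$$f((\sigma,x)_L)=2(|x\cap W|-s)+c,\qquad f((\sigma',y)_R)=2|y\cap W|+c.$$
In the NO distribution, right vertices use $1-c$ in place of $c$. In both distributions, unbalanced left vertices receive $-1$ and unbalanced right vertices receive $2t+2$.

On every edge we have $|x\cap W|-s\le|y\cap W|$, with equality exactly when the rule is live. Hence every YES function is monotone. In a NO function, each isolated edge of $\Gamma_W(\mathcal R)$ is violated with probability $1/2$.

### 4.2 Choosing the rules

Include each rule in $\mathcal R$ independently with probability $p$.

**Lemma 7.** Fix a typical $W$.

1. The expected number of isolated edges of $\Gamma_W(\mathcal R)$ is at least $e^{-10}n/32$.
2. Any two distinct vertices are connected in $\Gamma_W(\mathcal R)$ with probability at most $1/N$.

*Proof.* In $\Gamma_W$, the number of neighbors of a vertex that carry a given tag is at most
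$$\frac{(t/2+2s)^s(N/2+N/s^2)^s}{(s!)^2}\le\frac\Delta N.$$
So all degrees are at most $\Delta$.

(1) For a uniform $t$-set $x$, the variable $|x\cap W|$ has mean within $1$ of $t/2$ and variance at most $t/4$. By Chebyshev's inequality, at least $n/4$ left vertices satisfy $\big||x\cap W|-t/2\big|\le s$. All their neighbors along live rules are balanced. So each has degree at least
$$\frac{N(t/2-2s)^s(N/2-2N/s^2)^s}{(s!)^2}\ge e^{-5}\Delta_0=e^{-10}\Delta.$$
An edge of $\Gamma_W$ is present and isolated with probability at least $p(1-2\Delta p)=1/(8\Delta)$. This proves (1).

(2) Define the *label* of a vertex to be its side together with its tag. Suppose a simple path $u=z_0,z_1,\dots$ leads to $v$. Cut it at the first $j\ge1$ for which $z_j$ has the label of $v$ or of an earlier $z_i$. The labels of $z_0,\dots,z_{j-1}$ are then distinct.

A rule determines the labels of both ends of its edges. So two edges of this prefix with the same rule would have to be consecutive. That is impossible, because each rule generates a matching. Thus the prefix uses $j$ distinct rules, and it is present with probability $p^j$.

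There are at most $\Delta^{j-1}\cdot(j+1)\Delta/N$ such prefixes of length $j$ in $\Gamma_W$. The connection probability is therefore at most $\sum_{j\ge1}(j+1)4^{-j}/N<1/N$. ∎

The tester knows $\mathcal R$, so we need a version of Lemma 7(2) that holds for all query sets simultaneously.

A *view* is a triple $(U,W_0,Q)$, where $U\subseteq[N]$ has size $m$, $W_0\subseteq U$, and $Q$ is a set of $q$ vertices. A rule is *heavy for $U$* if $|(I\cup O)\cap U|\ge3s/2$. Let $\mathcal R_U$ consist of the rules in $\mathcal R$ that are not heavy for $U$.

We use Finner's inequality [Fi], in the manner of the read-$k$ tail bounds of [GLSS]. It states the following. Let $G_1,\dots,G_J$ be nonnegative functions of independent random variables, where each variable affects at most $D\ge1$ of the functions. Then
$$\mathbb E\prod_iG_i^{1/D}\le\prod_i(\mathbb EG_i)^{1/D}.$$

**Lemma 8.** For large $s$, there is a set $\mathcal R$ with the following properties.

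- **(i)** A NO function is $\varepsilon_0$-far with probability at least $2\varepsilon_0$.
- **(ii)** For every $U$ of size $m$, fewer than $m$ rules of $\mathcal R$ are heavy for $U$.
- **(iii)** For every view, let $W$ be uniform subject to $W\cap U=W_0$. The probability that $W$ is typical and two vertices of $Q$ are connected in $\Gamma_W(\mathcal R_U)$ is at most $q^2/N+4ms2^{-s/2}$.

*Proof.* We show that a random $\mathcal R$ satisfies (i) with probability at least $\varepsilon_0$, and each of (ii) and (iii) with probability $1-o(1)$.

(i) Let $Y\in[0,1]$ be the number of isolated edges violated by the NO function, divided by $n$. A uniform $W$ is typical with probability $1-o(1)$. By Lemma 7,
$$\mathbb EY\ge(1-o(1))e^{-10}/64\ge4\varepsilon_0.$$
So with probability at least $\varepsilon_0$ over $\mathcal R$, we have $\mathbb E[Y\mid\mathcal R]\ge3\varepsilon_0$. For such an $\mathcal R$, we have $\Pr[Y>\varepsilon_0\mid\mathcal R]\ge2\varepsilon_0$. Isolated edges are disjoint, so $Y>\varepsilon_0$ implies that the function is $\varepsilon_0$-far.

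(ii) For fixed $U$, the expected number of heavy rules in $\mathcal R$ is at most
$$p\,N^2\,\frac{4^sm^{3s/2}N^{s/2}}{(s!)^2}\le N\Big(\frac{16}t\Big)^s\Big(\frac{m^3}N\Big)^{s/2}\le N^{-2}.$$
By independence, at least $m$ of them occur with probability at most $N^{-2m}$. A union bound over at most $N^m$ sets $U$ finishes this part.

(iii) Fix a view. For each of the $J=2^{N-m}$ sets $W$ consistent with it, let $Y_W$ be the indicator of the event in (iii), as a function of $\mathcal R$. We must bound $\Phi=J^{-1}\sum_WY_W$.

Lemma 7 gives $\mathbb EY_W\le q^2/(2N)$, and so $\mathbb Ee^{Y_W}\le e^{q^2/N}$. The variable $Y_W$ depends only on the non-heavy rules that are live for $W$. A non-heavy rule has more than $s/2$ elements outside $U$. It is therefore live for at most $D=2^{-s/2}J$ of the sets $W$. Finner's inequality gives
$$\mathbb E\exp(2^{s/2}\Phi)\le\exp(2^{s/2}q^2/N).$$
By Markov's inequality, the bound in (iii) fails for this view with probability at most $e^{-4ms}$. There are at most $(2N)^mn^q\le2^{4ms}$ views, so a union bound applies. ∎

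### 4.3 Proof of Theorem 3

Fix $\mathcal R$ as in Lemma 8. Fix a deterministic adaptive algorithm that queries $q$ distinct vertices.

Consider an *ideal* experiment in which every balanced vertex receives its own independent bit $c$. Say that a *collision* occurs when two queried vertices lie in the same component of $\Gamma_W(\mathcal R)$. Until a collision occurs, every bit encountered in the YES or NO experiment is fresh and uniform. So each of these experiments can be coupled with the ideal one until the first collision. We show that a collision has probability $o(1)$ in the ideal experiment.

Fix the bits of the ideal experiment. The answer at $(\sigma,x)$ is now determined by $x\cap W$. So the algorithm is simulated by a decision tree that probes the membership in $W$ of at most $qt=m$ elements. Pad the tree so that it always probes exactly $m$ distinct elements.

Each leaf gives a view $(U,W_0,Q)$, where $U$ is the probed set. Conditioned on reaching this leaf, $W$ is uniform subject to $W\cap U=W_0$.

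If a rule is heavy for the final set $U$, there is a first moment at which $3s/2$ elements of $I\cup O$ have been probed. At that moment its other $s/2$ elements are unprobed. So it is live with conditional probability at most $2^{-s/2}$. Summing over the rules and using (ii),
$$\Pr[\text{some rule of }\mathcal R\text{ is live and heavy for }U]
\le2^{-s/2}\,\mathbb E|\mathcal R\setminus\mathcal R_U|
\le m2^{-s/2}.$$

If there is no such rule, then $\Gamma_W(\mathcal R)=\Gamma_W(\mathcal R_U)$. Applying (iii) at each leaf, the collision probability is at most
$$\Pr[W\text{ is not typical}]+m2^{-s/2}+q^2/N+4ms2^{-s/2}=o(1).$$
Thus every algorithm with $q$ queries, deterministic or randomized, distinguishes YES from NO with advantage $o(1)$.

Now take any $\varepsilon_0$-tester. Reduce its error to $\varepsilon_0/2$ by a constant number of repetitions. It then rejects YES with probability at most $\varepsilon_0/2$. By (i), it rejects NO with probability at least $2\varepsilon_0(1-\varepsilon_0/2)\ge\varepsilon_0$. So the repeated tester makes more than $q$ queries, and the original tester makes $\Omega(2^{s/20})$ queries. Since $n\le2^{2s^3}$, this is $2^{\Omega((\log n)^{1/3})}$. ∎
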